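\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{unnumberedtheorem}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\ord}{ord}
\newcommand{\N}{\mathbb{N}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sC}{\mathsf{C}}

\begin{document}

\title[Forced cycles of permissible blowups]{Forced Cycles of Permissible Blowups in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, the order of a hypersurface singularity can always be lowered by permissible blowups, whose centers are equimultiple for the hypersurface and for the residual factor of its coefficient ideal. We show that this fails in every positive characteristic, already for isolated singularities of dimension three, and even if intersections of exceptional components are allowed as additional centers.
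\end{abstract}

\maketitle

\section{Introduction}

\noindent The classical algorithms for embedded resolution in characteristic zero, which descend from Hironaka's proof \cite{Hir64}, agree in their first two steps \cite{Vil89, BM97, EH02}. One restricts attention to the points where the hypersurface $X$ has maximal order $c$. There one forms a coefficient ideal $K$ in one variable less and writes it as $K=M\cdot I$, with $M$ an exceptional monomial. The order of $I$ is the \emph{residual order}. The center is then chosen inside the locus where both $c$ and the residual order are constant. Such centers are called \emph{permissible}. All further components of the resolution invariant serve to select one of them, and after finitely many blowups the order drops.

These notions make sense in characteristic $p>0$ if maximal contact is replaced by weak maximal contact. Moh discovered that the residual order may then increase \cite{Moh87}. The points where it does, known as kangaroo points, were analyzed by Hauser \cite{Hau10} and by Hauser and Perlega \cite{HP19a}, with the aim of finding a way around them. For surfaces this succeeds with a corrected residual order \cite{HW14, HP24}.

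In higher dimension, Hauser and Perlega constructed cycles of point blowups along which the residual order tends to infinity \cite{HP19b}. Their cycles can be avoided by taking larger permissible centers, and they report that they could not find a cycle whose centers are forced; see also \cite[\S 3, comment (c)]{HP19a}. This leaves the question on which the whole approach depends: is there always \emph{some} sequence of permissible blowups which lowers the order?

We show that there is not. The following is a special case of Theorem \ref{main} in section~3.

\begin{unnumberedtheorem}
Let $p$ be any prime, let $n\geq p+3$ and $c=pn$, and let $N\geq(p+2)(c+n)$ be prime to $p$. In characteristic $p$, the threefold
\[(z^p+xyw^p)^n+x^{p+2}w^{c+n-1}+x^N+y^N+w^N=0\]
has an isolated singularity of order $c$ at the origin. After any finite sequence of permissible blowups, its strict transform still has a point of order $c$. This remains true if the combinatorial centers cut out by exceptional components are allowed as well.
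\end{unnumberedtheorem}

When $n$ is a power of $p$ the equation is purely inseparable. In characteristic $2$, for instance, one may take
\[z^{16}+x^8y^8w^{16}+x^4w^{23}+x^{97}+y^{97}+w^{97}.\]
No kangaroo point occurs along the sequence of points used in the proof: after the first blowup the residual order is constant. So the increase of the residual order is not the only obstruction. A second result, Theorem \ref{loop}, gives for $p\geq5$ a singularity of order $p^2$ which forced blowups carry through a kangaroo point back to itself.

The closest earlier work is \cite{HP19b}. From there we take the plan of combining one translation, which produces a removable $p$-th power as in \cite{Moh87, Hau10}, with monomial blowups that rebuild the equation. The new element is the place where the removal acts, which lets us exclude all larger permissible centers. Two counterexamples of Spivakovsky are related in spirit. One concerns a combinatorial model of the problem, Hironaka's hard polyhedra game \cite{Spi82}; the other concerns the strategy of blowing up equimultiple centers of maximal dimension \cite{Spi89}.

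Our results restrict the centers that a resolution procedure can use. They do not contradict the existence of resolutions, which is known for threefolds in non-embedded form \cite{CP08, CP09}; for recent announcements in higher dimension see \cite{JS26}. Approaches built on other invariants can be found in \cite{BV13, KM18}.

\section{Setting}

\noindent We recall the definitions of \cite[\S 2]{HP19a} for principal ideals. Let $\kk$ be an algebraically closed field of characteristic $p>0$, let $R$ be a power series ring in four variables over $\kk$, and let $f\in R$ have order $c\geq2$. A regular closed subscheme $Z$ of $\operatorname{Spec}(R)$, with ideal $I_Z$, lies in the \emph{equimultiple locus} of $f$ if $\ord_Zf=c$, that is, if $f\in I_Z^c$.

Let $V=V(u)$ be a regular hypersurface. Choose a subring $Q\cong R/(u)$ with $R=Q[[u]]$, and expand elements $h\in R$ as $h=\sum h_iu^i$ with $h_i\in Q$. The \emph{coefficient ideal} of $f$ is
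\[K=\sum_{i<c}\,(h_i,\ h\in (f))^{\frac{c!}{c-i}}\subset Q.\]
We measure its orders, and also the exceptional multiplicities, in units of $(c-1)!$. Thus, for a regular $Z\subset V$ in the equimultiple locus of $f$, we put
\[\mu_Z(V)=\frac{\ord_ZK}{(c-1)!}=\min_{i<c}\ \frac{c}{c-i}\,\ord_Zf_i\ \geq\ c.\]
This number does not depend on $Q$. Indeed, for rational $\delta\geq1$, the inequality $\mu_Z(V)\geq c\delta$ is equivalent to $f\in\sum_{i=0}^cu^iI_Z^{\lceil(c-i)\delta\rceil}$. If $Z$ is the closed point we write $\mu(V)$.

The hypersurface $V$ has \emph{weak maximal contact} if it maximizes $\mu(V)$. (In \cite{HP19a} a further condition is placed on the strict transforms of $V$. Omitting it can only enlarge the class of centers below.) All our equations will have initial form $z^c$ in regular parameters $(z,x,y,w)$. Then $\mu(V(z))>c$, so every hypersurface of weak maximal contact is tangent to $V(z)$. By Weierstrass preparation it has the form $V(z-g)$ with $g\in\kk[[x,y,w]]$, and we may compute with $Q=\kk[[x,y,w]]$. A regular subscheme $Z$ of $V(z-g)$ is then given by a regular prime ideal $P$ of $Q$.

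Let $D$ be a normal crossings divisor supported on the exceptional components of earlier blowups; multiplicity zero is allowed. The hypersurface $V$ is \emph{compatible} with $D$ if it has normal crossings with $D$ and if, for some choice of $Q$, one has $K=M\cdot I$, where $M$ is the ideal of the restriction of $(c-1)!\cdot D$ to $V$. For a compatible $V$ of weak maximal contact, the \emph{residual order} of $(f,D)$ is
\[\frac{\ord I}{(c-1)!}=\mu(V)-\ord D.\]

Let $Z$ be regular, have normal crossings with $D$, and lie in the equimultiple locus of $f$ and in a compatible hypersurface $V$ of weak maximal contact. The center $Z$ is \emph{permissible} if $V$ can be chosen so that $Z$ lies in the equimultiple locus of $I$, that is,
\begin{equation}\mu_Z(V)-\ord_ZD=\mu(V)-\ord D.\tag{$\ast$}\label{perm}\end{equation}
This includes the permissible centers of \cite{HP19b}. We call $Z$ \emph{combinatorial} if it is the intersection of $V$ with one or more exceptional components; here nothing is required of $I$. The auxiliary blowups which reduce exceptional multiplicities in \cite[\S 3, comment (b)]{HP19a} and in \cite{HP19b} are of this kind. A center is \emph{admissible} if it is permissible or combinatorial.

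Under the blowup of an admissible center with exceptional divisor $E$, the series $f$ is replaced by its strict transform, and $D$ by
\[D'=D^s+(\mu_Z(V)-c)\cdot E,\]
where $D^s$ is the strict transform of $D$.

Finally, let $X$ be a hypersurface in $W_0=\A^4_\kk$ of order $c$ at the origin, and put $D_0=0$. Consider a sequence of blowups $\cdots\to W_2\to W_1\to W_0$, with strict transforms $X_i$ of $X$ and divisors $D_i$. It is called admissible, respectively permissible, if each center lies in the locus where $X_i$ has order $c$ and is admissible, respectively permissible, in the completed local ring at each of its closed points.

\section{Results}

\noindent The main result is the following. The theorem of the introduction is the case $\ell=1$.

\begin{theorem}\label{main}
Let $\ell\geq1$ and $n\geq\ell(p+3)$ be integers, and put
\[c=pn,\qquad d=n-\ell,\qquad m=c+d.\]
Let $N\geq(p+2)(c+n)$ be prime to $p$, and let $X\subset\A^4_\kk$ be defined by
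\[f=(z^p+xyw^p)^n+x^{\ell(p+2)}w^m+x^N+y^N+w^N.\]
\begin{enumerate}
\item The hypersurface $X$ has finitely many singular points, and has order $c$ at the origin.\smallskip

\item For every finite or infinite admissible sequence of blowups there are closed points $\xi_i\in X_i$, with $\xi_0=0$ and $\xi_{i+1}$ above $\xi_i$, such that $X_i$ has order $c$ at $\xi_i$. Once the origin has been blown up, the residual order at $\xi_i$ is always $m$.\smallskip

\item If the sequence is permissible, the $\xi_i$ can be chosen so that the closed point is the only permissible center at $\xi_i$. More precisely, let $Z$ be a regular germ of positive dimension at $\xi_i$ which lies in the equimultiple locus of $X_i$ and in a hypersurface $V$ of weak maximal contact. Then
\[\mu_Z(V)-\ord_ZD_i\leq m-\ell.\]
\end{enumerate}
\end{theorem}

In these examples it is the shape of the equation that recurs. In the next one, the singularity itself recurs, together with its exceptional multiplicity.

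\begin{theorem}\label{loop}
Let $p\geq5$, and consider
\[f=z^{p^2}+x^{p^3}(y^p+xw^{p-1}),\qquad D=p^3\cdot V(x).\]
There is a sequence of $\frac{p+3}{2}$ completed local point blowups after which the transform of $(f,D)$ is isomorphic to $(f,D)$. At each step the closed point is the only permissible center. The order is always $p^2$, and the residual order takes the values
\[p,\ p-1,\ \ldots,\ p-1,\ p-2,\ p.\]
\end{theorem}

\noindent\textbf{Comments.}
(a) Theorem \ref{main} applies to every rule for choosing admissible centers, whether or not it is local, canonical, or dependent on earlier blowups. In particular, the characteristic zero algorithms, transcribed with weak maximal contact, cannot be repaired by changing the components of the invariant which follow the residual order. Nor can a corrected residual order help as long as the centers remain admissible.

(b) The gap $\ell$ in assertion (3) is arbitrary. So no new centers appear along the sequence if one tolerates a failure of \eqref{perm} by a fixed amount, provided $\ell$ is taken larger than that amount.

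(c) The mechanism is as follows. The residual factor is governed by the two monomials $w^c\cdot w^d$ and $w^c\cdot x^{t_1}y^{t_2}$. The first gives the residual order. The second keeps curves in the exceptional divisor from being permissible as long as its exceptional exponents are smaller than $d$. For $p=2$, $n=8$, $d=7$, the vector $(t_1,t_2)$ runs through
\[(3,8)\to(4,8)\to(5,8)\to(5,6)\to(4,6)\to(3,8).\]
Here $x$ is always exceptional, and $y$ only at $(5,6)$ and $(4,6)$. The last arrow involves the translation $y\mapsto y+1$. In characteristic zero this would erase $y$ from the monomial, and the residual order would drop. In characteristic $p$ a $p$-th power is absorbed into $z$, and a factor $y^n$ remains. Since $n>d$, the next blowups raise $t_1$ again. One would like to remove this factor by blowing up $V(z,y,w)$, but that curve is not contained in the singular locus.

(d) Theorem \ref{loop} shows that no function of the isomorphism class of $(f,D)$ can decrease in the long run under permissible blowups. In contrast to Theorem \ref{main}, it makes no assertion about combinatorial centers.

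(e) The point centers are forced among the permissible ones. They are not forced in the stronger sense, also mentioned in \cite{HP19b}, that all singularities of the cycle are isolated: after the first blowup in Theorem \ref{main}, the curve $V(z,x,w)$ lies in the equimultiple locus of $f$. We make no claim about sequences which use such curves. The theorem says that any reduction of the order by regular equimultiple centers \emph{must} use a center that is not admissible. Our examples do not cover the order $c=p$, and their residual order is bounded.

\section{Auxiliary Results}

\noindent Fix $\ell,n,c,d,m$ as in Theorem \ref{main}. We describe a class of singularities in which one can stay whatever admissible center is chosen. Write $x_1=x$ and $x_2=y$. For $a\in\N^2$ put $\xx^a=x^{a_1}y^{a_2}$ and $|a|=a_1+a_2$.

There are $2p+1$ \emph{stages}, arranged in a cycle
\[\sF_0\to\sF_1\to\cdots\to\sF_p\to\sC_0\to\cdots\to\sC_{p-1}\to\sF_0.\]
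The letters stand for free point and corner. Each stage comes with a set of \emph{exceptional variables} and a vector $\sigma\in\N^2$:
\[\begin{array}{l|c|c}
\text{stage}&\text{exceptional variables}&\sigma\\ \hline
\sF_k,\ \ 0\leq k\leq p& x&(p+3-k,\,0)\\
\sC_k,\ \ 0\leq k\leq p-1& x,\ y&(k+3,\,2)
\end{array}\]
A pair $(f,D)$ is \emph{standard} of stage $\sF_k$ or $\sC_k$ if there are regular parameters $(z,x,y,w)$ and vectors $a,r,e\in\N^2$ with the following properties.
\begin{enumerate}
\item[(S1)] One has
\[f=(z^p+\xx^aw^p)^n+\xx^r\cdot G,\]
where $G$ lies in the ideal $(w,\xx^{\sigma+e})^m$ of $Q=\kk[[x,y,w]]$ and $G(0,0,w)$ has order $m$.\smallskip

\item[(S2)] One has $a\equiv(k,1)$ modulo $p$, and
\[n\cdot a=r+t,\qquad\text{where}\quad t=(n,n)-\ell\cdot\sigma+d\cdot e.\]
At the stages $\sF_k$, moreover, $a_2=1$ and $r_2=e_2=0$.\smallskip

\item[(S3)] The exceptional components are the $V(x_i)$ with $x_i$ an exceptional variable, and $V(x_i)$ has multiplicity $r_i$ in $D$.\smallskip

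\item[(S4)] The ideal generated by $f$ and its first partial derivatives contains a power of the product of the exceptional variables.
\end{enumerate}
The vector $e$ records the effect of combinatorial blowups. It stays zero if only permissible ones are used.

\begin{proposition}
Let $(f,D)$ be standard and let $Z$ be an admissible center. Then the blowup of $Z$ has a closed point at which the transform of $(f,D)$ is again standard. If $Z$ is the closed point and $e=0$, then $e=0$ also for the transform.
\end{proposition}

The proof needs two lemmata. Lemma \ref{bounds} bounds the order of the coefficient ideal simultaneously for all hypersurfaces $V(z-g)$. Lemma \ref{centers} uses these bounds to list the admissible centers.

\begin{lemma}\label{bounds}
Let $f=(z^p+A)^n+B$ have order $c$, with $A,B\in Q$. Let $V=V(z-g)$, and let $Z\subset V$ be a regular subscheme in the equimultiple locus of $f$, given by the prime ideal $P$ of $Q$.
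\begin{enumerate}
\item Suppose that $P$ is generated by some of the variables, and that $B$ contains a monomial $\beta$ whose $w$-exponent is not divisible by $n$. Then $\mu_Z(V)\leq\ord_P\beta$.
\item Suppose that $P$ is generated by some of the variables, that $A$ is a monomial but not a $p$-th power, and that $A^n$ does not occur in $B$. Then $\mu_Z(V)\leq n\cdot\ord_PA$.
\item Suppose that $x_i\in P$ and $w\notin P$, and that $B=\xx^rG$, where $G$ is congruent modulo $x_i$ to a unit times $w^m$. Then $\mu_Z(V)\leq\ord_P\xx^r+d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=z-g$ and $\varphi=g^p+A$, so that $f=(u^p+\varphi)^n+B$. The coefficient of $u^0$ gives
\begin{equation}\mu_Z(V)\leq\ord_P(\varphi^n+B).\tag{$\ast\ast$}\label{const}\end{equation}

Assume first that $n$ is not a power of $p$, and let $q<n$ be the largest power of $p$ dividing $n$. The coefficient of $u^{c-pq}$ is $\binom nq\varphi^q$, and $\binom nq\not\equiv0$ modulo $p$. Hence $\mu_Z(V)\leq n\cdot\ord_P\varphi$. Together with \eqref{const} this yields $\mu_Z(V)\leq\ord_PB$. The last inequality gives (1). It also gives (3), since $G\notin P$ in that case. In case (2) the monomial $A$ occurs in $\varphi$, so $\ord_P\varphi\leq\ord_PA$.

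Assume now that $n$ is a power of $p$. Then $\varphi^n=g^c+A^n$ lies in $\kk[[x^n,y^n,w^n]]$. In case (1) the monomial $\beta$ therefore occurs in $\varphi^n+B$. In case (2) the monomial $A^n$ occurs there, as it is not a $c$-th power. Both assertions follow from \eqref{const}.

For (3), let $\partial$ be the Hasse derivative of order $d$ with respect to $w$. It annihilates $\varphi^n$ because $0<d<n$, so $\partial(\varphi^n+B)=\xx^r\partial G$. Since $c$ is a power of $p$ larger than $d$, we have $\binom{c+d}{d}\equiv1$ modulo $p$. Thus $\partial G$ is congruent modulo $x_i$ to a unit times $w^c$, and $\partial G\notin P$. As $\partial$ lowers the order along $P$ by at most $d$, assertion (3) follows from \eqref{const}.
\end{proof}

\begin{lemma}\label{centers}
Let $(f,D)$ be standard.
\begin{enumerate}
\item The initial form of $f$ is $z^c$. The hypersurface $V(z)$ has weak maximal contact and is compatible with $D$, and the residual order is $m$.
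\item Let $Z$ be regular of positive dimension, contained in the equimultiple locus of $f$ and in a hypersurface $V$ of weak maximal contact. Then either
\[\mu_Z(V)-\ord_ZD\leq m-\ell,\]
or $Z=V(z,x_i,w)$ for an exceptional variable $x_i$ with $e_i\geq1$.
\item Every admissible center appears in the following table. The last column gives the multiplicity of the new exceptional component in $D'$.
\[\begin{array}{l|l|l}
\text{center}&\text{necessary condition}&\text{multiplicity}\\ \hline
V(z,x,y,w)&&|r|+d\\
V(z,x,y)&x,y\text{ exceptional},\ |r|\geq c&|r|-c\\
V(z,x_i)&x_i\text{ exceptional},\ r_i\geq c&r_i-c\\
V(z,x_i,w)&x_i\text{ exceptional},\ e_i\geq1&r_i+d
\end{array}\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=\xx^aw^p$ and $B=\xx^rG$, so that $A^n=\xx^{r+t}w^c$. For exceptional $x_i$ we have $2\leq\sigma_i\leq p+3$, and at every stage $|\sigma|\leq p+4$. Since $n\geq\ell(p+3)$, it follows that
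\[t\in\N^2,\qquad|t|\geq 2n-\ell(p+4)\geq d,\]
and that
\[t_i\leq n-2\ell=d-\ell\qquad\text{if $x_i$ is exceptional and $e_i=0$.}\]

We check the hypotheses which Lemma \ref{bounds} places on $A$ and $B$. The monomial $\beta=\xx^rw^m$ occurs in $B$, and $m\equiv d\not\equiv0$ modulo $n$. The monomial $A$ is not a $p$-th power, since $a_2\equiv1$ modulo $p$. By (S1), every monomial of $G$ with $w$-exponent $c$ has $x$-exponent at least $d(\sigma_1+e_1)$. This exceeds $t_1$ by $n(\sigma_1-1)>0$, so $A^n$ does not occur in $B$. Finally, if $x_i$ is exceptional, then $\sigma_i>0$, and (S1) shows that $G$ is a unit times $w^m$ modulo $x_i$.

(1) We have $\ord A>p$ and $\ord B>c$, so the initial form is $z^c$. Both $A^n$ and $B$ are divisible by $\xx^r$, so $V(z)$ is compatible with $D$. Both have order at least $|r|+m$, so $\mu(V(z))\geq|r|+m$. By Lemma \ref{bounds}~(1), no hypersurface gives a larger value. Hence $V(z)$ has weak maximal contact, and the residual order is $m$.

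(2) Let $P\subset Q$ define $Z$ in $V=V(z-g)$. The series $f$ and its partial derivatives vanish on $Z$, so $P$ contains an exceptional variable $x_i$ by (S4). If $w\notin P$, Lemma \ref{bounds}~(3) gives
\[\mu_Z(V)-\ord_ZD\leq d\leq m-\ell.\]
If $w\in P$, then $P=(x_i,w)$, because $Z$ has positive dimension. As $f\equiv z^c$ modulo $(x_i,w)$, we get $Z=V(z,x_i,w)$. By Lemma \ref{bounds}~(2),
\[\mu_Z(V)-\ord_ZD\leq n(a_i+p)-r_i=t_i+c.\]
This is at most $m-\ell$ if $e_i=0$.

(3) A permissible center satisfies $\mu_Z(V)=\ord_ZD+m$. By (2) it therefore belongs to the first or the last row, with the stated multiplicity.

Let $Z$ be combinatorial, so that $P=(x_i,\ i\in T)$ for a non-empty set $T$ of exceptional indices. Put $r_T=\sum_{i\in T}r_i$. Compatibility gives $\mu_Z(V)\geq r_T$, and Lemma \ref{bounds}~(1) gives the opposite inequality. So $r_T=\mu_Z(V)\geq c$. In particular $A$ and $B$ lie in $P$, and $f\equiv z^c$ modulo $P$. Hence $Z=V(z,x_i,\ i\in T)$, which gives the two middle rows.
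\end{proof}

\begin{proof}[Proof of the proposition]
We go through the table of Lemma \ref{centers}. In each case the new point lies in the $x_j$-chart for some $j\in\{1,2\}$. Write $\pi$ for the corresponding substitution and $f'=x_j^{-c}\pi(f)$ for the strict transform. New data are marked by a prime, and entries which are not mentioned stay unchanged.

Condition (S4) is preserved in all cases. Indeed, the Jacobian determinant of $\pi$ is a power of $x_j$. By the chain rule, the images of $f$ and of its partial derivatives lie, after inverting $x_j$, in the ideal generated by $f'$ and its partial derivatives. Moreover, the old exceptional variables become units times monomials in the new ones. Condition (S3) will follow by comparing $r_j'$ with the last column of the table. For (S1), observe that the requirement on $G$ amounts to an expression
\[G=\sum_{\nu=0}^mG_\nu\cdot w^\nu\cdot\xx^{(m-\nu)(\sigma+e)}\]
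with $G_\nu\in Q$ and $G_m$ a unit.\medskip

\emph{The center $V(z,x_j)$, with $r_j\geq c$.} Take the origin of the $x_j$-chart, $z\mapsto x_jz$. Then $G$ is unchanged, and
\[a_j'=a_j-p,\qquad r_j'=r_j-c.\]
Here $a_j'\geq0$, since $na_j\geq r_j\geq c$. The vector $na-r$ and the residue of $a$ modulo $p$ are unchanged. So the transform is standard of the same stage.\medskip

\emph{The center $V(z,x_j,w)$, with $e_j\geq1$.} Take the origin of the $x_j$-chart, $z\mapsto x_jz$, $w\mapsto x_jw$. Then $a$ is unchanged. With $G'=x_j^{-m}\pi(G)$ and
\[r_j'=r_j+d,\qquad e_j'=e_j-1,\]
the transform is standard of the same stage.\medskip

\emph{The centers $V(z,x,y,w)$ and $V(z,x,y)$.} These will advance the stage by one step. Put $\varepsilon=0$ for the first center and $\varepsilon=1$ for the second. Let $j=2$ at stage $\sF_p$, and $j=1$ at all other stages. The $x_j$-chart is given by
\[z\mapsto x_jz,\qquad x_i\mapsto x_jx_i\ \ (i\neq j),\qquad w\mapsto x_j^{1-\varepsilon}w.\]
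Put $G'=x_j^{-(1-\varepsilon)m}\pi(G)$ and
\[a_j'=|a|-\varepsilon p,\qquad r_j'=|r|+d-\varepsilon m,\qquad\sigma_j'=|\sigma|-1,\qquad e_j'=|e|+\varepsilon.\]
These numbers are non-negative; for $\varepsilon=1$ this uses $n|a|\geq|r|\geq c$. Substitution gives
\[f'=(z^p+\xx^{a'}w^p)^n+\xx^{r'}G',\qquad G'=\sum_{\nu=0}^m\pi(G_\nu)\cdot w^\nu\cdot\xx^{(m-\nu)(\sigma'+e')}.\]
Using $d+\ell=n$ and $m-d=c$, we find
\[na_j'=|r|+2n-\ell|\sigma|+d|e|-\varepsilon c=r_j'+n-\ell\sigma_j'+de_j',\]
which is the equation required in (S2). Further, $a_j'\equiv k+1$ modulo $p$.

For the steps $\sF_k\to\sF_{k+1}$, $\sF_p\to\sC_0$ and $\sC_k\to\sC_{k+1}$, the vector $\sigma'$ equals $(p+2-k,0)$, $(3,2)$ and $(k+4,2)$, respectively. The residue of $a'$ is $(k+1,1)$, $(0,1)$ and $(k+1,1)$, respectively. These are the values prescribed for the next stage. So the transform is standard at the origin of the chart.

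It remains to treat the stage $\sC_{p-1}$. Here $\sigma_1'=p+3$, and $p$ divides $a_1'$. We choose the point $(z,x,y,w)=(0,0,1,0)$ of the $x$-chart. The only exceptional component through it is the new one, $V(x)$. The series $\pi(G_\nu)$ lie in $\kk[y][[x,w]]$, and $\pi(G_m)$ is congruent to a non-zero constant modulo $(x,w)$. So we may replace $y$ by $1+y$, and obtain
\[f'=\big(z^p+x^{a_1'}(1+y)^{a_2}w^p\big)^n+x^{r_1'}G'',\]
where $G''\in(w,x^{p+3+e_1'})^m$ and $G''(0,0,w)$ has order $m$. Put
\[\tilde z=z+x^{a_1'/p}\,w,\qquad\tilde y=(1+y)^{a_2}-1.\]
Since $a_2\equiv1$ modulo $p$, the elements $(\tilde z,x,\tilde y,w)$ are regular parameters. As the characteristic is $p$,
\[f'=\big(\tilde z^p+x^{a_1'}\,\tilde y\,w^p\big)^n+x^{r_1'}G''.\]
This is standard of stage $\sF_0$, with vectors $(a_1',1)$, $(r_1',0)$ and $(e_1',0)$.

If $\varepsilon=0$ and $e=0$, the formulas give $e'=0$. This proves the last assertion.
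\end{proof}

\section{Proofs of the Theorems}

\noindent In view of the proposition, the main task for Theorem \ref{main} is to show that the first blowup is forced and produces a standard pair.

\begin{proof}[Proof of Theorem \ref{main}]
The initial form of $f$ at the origin is $z^c$. Suppose that the singular locus of $X$ contains an irreducible curve. As $f$ is monic in $z$, one of $x,y,w$ is non-constant on this curve. Its function field thus has a non-archimedean absolute value, trivial on $\kk$, with $\lambda=\max(|x|,|y|,|w|)>1$.

Put $h=z^p+xyw^p$. Since $\ell(p+2)+m<N$, the equation $f=0$ gives $|h|\leq\lambda^{N/n}$. Let $v$ be one of $x,y,w$ with $|v|=\lambda$. Then
\[\partial_vf=Nv^{N-1}+nh^{n-1}\partial_v(xyw^p)+\partial_v(x^{\ell(p+2)}w^m).\]
The first summand has absolute value $\lambda^{N-1}$. The second has absolute value at most $\lambda^{N-N/n+p+1}$, which is smaller because $N/n>p+2$. The third is smaller because of its degree. So $\partial_vf$ does not vanish on the curve, a contradiction. This proves (1).

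By (1), the first center which passes through the origin is, near the origin, the point itself. Since $n(p+2)\geq\ell(p+2)+m$, we have $\mu(V(z))\geq\ell(p+2)+m$ there. By Lemma \ref{bounds}~(1), no hypersurface gives a larger value. The first exceptional component therefore has multiplicity
\[r_1=\ell(p+2)+m-c=n+\ell(p+1).\]
At the origin of the $x$-chart, the strict transform is
\[(z^p+x^2yw^p)^n+x^{r_1}\big(w^m+x^{N-c-r_1}(1+y^N+w^N)\big).\]
This is standard of stage $\sF_2$, where $\sigma=(p+1,0)$, with $a=(2,1)$, $r=(r_1,0)$ and $e=0$. Indeed, (S1) holds because
\[N-c-r_1\geq(p+1)(c+n-\ell)=(p+1)m,\]
and (S2) reads $2n=r_1+n-\ell(p+1)$. Condition (S3) has just been checked. Condition (S4) follows from (1) by the chain rule, as in the proof of the proposition.

We now choose the points $\xi_i$ inductively. If the center in $W_i$ does not contain $\xi_i$, let $\xi_{i+1}$ be the unique point above $\xi_i$. The first time it does, take the point just described. At all later times, take the point provided by the proposition. From the blowup of the origin onwards, the pair at $\xi_i$ is standard. Lemma \ref{centers}~(1) then gives assertion (2).

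Suppose that the sequence is permissible. As long as $e=0$, Lemma \ref{centers}~(2) gives the inequality of assertion (3). By \eqref{perm}, the closed point is then the only permissible center, and blowing it up preserves $e=0$. Assertion (3) follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loop}]
Put $c=p^2$ and $k=\frac{p-1}{2}\geq2$. Define
\[s_i=p^3-ip(p-1)\quad(0\leq i\leq k),\qquad s=s_k+p-p^2=p\cdot\frac{p^2+1}{2}.\]
Then $s_k+s=p^3+p^2$. Blow up the closed point $k$ times, passing each time to the origin of the $x$-chart, and once more, passing to the origin of the $y$-chart. The successive equations are $f^{(i)}=z^c+F_i$, where
\begin{align*}
F_0&=x^{p^3}\cdot(y^p+xw^{p-1}),\\
F_i&=x^{s_i-i+1}\cdot(x^{i-1}y^p+w^{p-1})\qquad(1\leq i\leq k),\\
F_{k+1}&=x^{s_k-k+1}y^{s-k}\cdot(x^{k-1}y^k+w^{p-1}).
\end{align*}
Write these factorizations as $F_i=\xx^r\cdot H_i$. Each $F_i$ has order larger than $c$. For $Z\subset V=V(z-g)$, given by $P\subset Q$, we have
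\[\mu_Z(V)=\ord_P(F_i+g^c).\]
Neither of the two monomials of $F_i$ is a $c$-th power, so both occur in $F_i+g^c$ for every $g$. Hence $V(z)$ has weak maximal contact. In each step, the exponent of the chart variable in $\xx^r$ is the order of the preceding $F_i$ minus $c$. So $\xx^r$ defines the transform of $D$. The residual orders are the orders of the $H_i$, namely $p$, then $k$ times $p-1$, and then $p-2$.

Blow up the closed point once more, and pass to the point $y=1$ of the $x$-chart. The equation becomes
\[z^c+x^{p^3}(1+y)^s+x^{p^3+1}(1+y)^{s-k}w^{p-1},\]
and the divisor becomes $p^3\cdot V(x)$. Neither $\frac sp=\frac{p^2+1}{2}$ nor $p-1$ is divisible by $p$. We may therefore take as new regular parameters
\[\tilde z=z+x^p,\qquad x,\qquad\tilde y=(1+y)^{s/p}-1,\qquad\tilde w=(1+y)^{\frac{s-k}{p-1}}\cdot w.\]
In these, the equation is $\tilde z^c+x^{p^3}(\tilde y^p+x\tilde w^{p-1})$. So $(f,D)$ has reappeared after $k+2=\frac{p+3}{2}$ blowups.

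It remains to show that the centers are forced. Let $Z\subset V(z-g)$ be a permissible center for $f^{(i)}$, given by $P\subset Q$. By \eqref{perm},
\[\ord_P(F_i+g^c)=\ord_P\xx^r+\ord H_i\geq\ord_P\xx^r+p-2.\]
The Hasse derivative of $f^{(i)}$ of order $p-1$ with respect to $w$ is a monomial in the exceptional variables. It vanishes on $Z$, so $P$ contains an exceptional variable $x_j$.

The derivative $\partial_w(F_i+g^c)$ equals $-\xx^rxw^{p-2}$ for $i=0$, and $-\xx^rw^{p-2}$ otherwise. Its order along $P$ is at least $\ord_P\xx^r+p-3\geq\ord_P\xx^r+2$. This forces $w\in P$.

If $Z$ were not the closed point, we would thus have $P=(x_j,w)$. But the first monomial of $H_i$ has order at most $k$ along this ideal, and its product with $\xx^r$ occurs in $F_i+g^c$. Since $k<p-2$, this contradicts the inequality above.
\end{proof}

\end{document}
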